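\documentclass[a4paper,11pt]{article}
\usepackage{amsfonts,amssymb,amsthm,cite,amsmath,amstext}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{conjecture}{Conjecture}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}{Proposition}[section]

\newcommand{\ddc}{dd^c}
\newcommand{\e}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\tr}{\operatorname{tr}}

\title{\textbf{Weak transcendental holomorphic Morse inequalities without special metrics}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The weak transcendental holomorphic Morse inequality is now known on compact K\"ahler manifolds. We study it on compact complex manifolds, with no assumption on their hermitian metrics. In dimension three we prove it, with the optimal constant and with the existence of a K\"ahler current, when the first class is tame, for instance semipositive. Hence a compact complex threefold carrying a closed semipositive $(1,1)$-form of positive volume is bimeromorphic to a K\"ahler manifold. In every dimension we prove the sharp volume bound for the difference of two tame classes.
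\end{abstract}
\tableofcontents

\section{Introduction}

By a theorem of Siu and Demailly (ref. \cite{Siu84, Dem85}), a compact complex manifold is Moishezon as soon as it carries a semipositive line bundle of positive top self-intersection. No K\"ahler metric is assumed there. One is produced, on a modification, from the sections given by the holomorphic Morse inequalities. For classes which are not rational, Boucksom, Demailly, P\u{a}un and Peternell expect the following substitute.

\begin{conjecture}\label{conj}
(ref. \cite[Conjecture 10.1(ii)]{BDPP13}) Let $\{\alpha\},\{\beta\}$ be nef classes on a compact complex manifold $X$ of dimension $n$, with $\{\alpha\}^n-n\{\alpha\}^{n-1}\cdot\{\beta\}>0$. Then $\{\alpha-\beta\}$ contains a K\"ahler current, and
\begin{equation}\label{morse}
\vol(\{\alpha-\beta\})\geq \{\alpha\}^n-n\{\alpha\}^{n-1}\cdot\{\beta\}.
\end{equation}
\end{conjecture}

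We fix the terminology. Manifolds are connected, $n\geq2$, classes lie in $H^{1,1}_{BC}(X,\mathbb R)$, and $\ddc=i\partial\bar\partial$. Let $\omega$ be a hermitian metric. The class $\{\alpha\}$ is nef if for each $\e>0$ there is a smooth function $\varphi_\e$ with
\begin{equation}\label{nef}
\alpha_\e:=\alpha+\e\omega+\ddc\varphi_\e>0,\qquad \sup\varphi_\e=0.
\end{equation}
A K\"ahler current is a closed current which dominates a hermitian metric. The volume of a class is the supremum of $\int_XT_{ac}^n$ over its positive currents $T$, where $T_{ac}$ is the absolutely continuous part.

Following a method of Chiose \cite{Chi16}, Xiao \cite{Xia15} obtained the K\"ahler current with $4n$ in place of $n$, under the assumption that $\ddc\omega^k=0$ for all $k$. For $n=3$ he only needs $\ddc\omega=0$. On K\"ahler manifolds Popovici \cite{Pop16} reached the constant $n$. The bound (\ref{morse}) was proved by Witt Nystr\"om \cite{WN19} on projective manifolds, and recently by Tosatti on K\"ahler manifolds.

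\begin{theorem}
(ref. \cite{Tos26}) Conjecture \ref{conj} is true if $X$ is K\"ahler.
\end{theorem}

The stronger part (i) of the conjecture in \cite{BDPP13} has since been treated on projective manifolds, on K\"ahler threefolds, and conditionally on all K\"ahler manifolds \cite{LMMQ26}.

Outside the K\"ahler case, the known results for transcendental classes assume something about the metrics of $X$. Nguyen \cite{Ngu16} treats a single semipositive class when there is a pluriclosed metric (see also \cite{LWZ24}). Guedj and Lu \cite{GL22} obtain the K\"ahler current when the masses $\int_X(\omega+\ddc u)^n$ are bounded over all $\omega$-psh functions $u$. This last property is not automatic: Xia and Zhang \cite{XZ26} have shown that it fails on a Hopf threefold.

Here we assume nothing about $X$. We ask instead that the potentials in (\ref{nef}) do not degenerate too fast.

\begin{definition}
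A nef class $\{\alpha\}$ is \emph{tame} if one can choose $\varphi_\e$ in (\ref{nef}) with $\osc\varphi_\e=o(\e^{-1/(n-1)})$ as $\e\to0$.
\end{definition}

Semipositive classes are tame. So are the classes containing a positive current with bounded potentials, by Demailly's regularization theorem \cite{Dem92}.

\begin{theorem}\label{main}
Let $X$ be any compact complex threefold. Let $\{\alpha\},\{\beta\}$ be nef classes with $\{\alpha\}$ tame and
$$\{\alpha\}^3-3\{\alpha\}^2\cdot\{\beta\}>0.$$
Then $\{\alpha-\beta\}$ contains a K\"ahler current and (\ref{morse}) holds.
\end{theorem}

Manifolds carrying a K\"ahler current are those of the Fujiki class $\mathcal C$, and they have K\"ahler modifications \cite{DP04}. So the case $\beta=0$ gives the transcendental form of the Siu--Demailly theorem in dimension three.

\begin{corollary}
A compact complex threefold carrying a closed $(1,1)$-form $\alpha\geq0$ with $\int_X\alpha^3>0$ is bimeromorphic to a K\"ahler manifold.
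\end{corollary}

In higher dimension we obtain the volume bound.

\begin{theorem}\label{volume}
Let $\{\alpha\},\{\beta\}$ be nef classes on a compact complex manifold $X$ of dimension $n$, with $\{\alpha\}^n-n\{\alpha\}^{n-1}\cdot\{\beta\}>0$. Then $\{\alpha-\beta\}$ contains a positive current and (\ref{morse}) holds in each of the following cases:\\
$(a)$ both classes are tame;\\
$(b)$ $n=3$ and $\{\beta\}$ is tame;\\
$(c)$ $X$ has a hermitian metric with $\ddc\omega^k=0$ for all $k$.
\end{theorem}

Case $(c)$ is already known from \cite{Chi16, Tos26}. It is listed because the same proof gives it and we use it below.

\begin{remark}
We do not prove Conjecture \ref{conj} in full. For arbitrary nef classes it remains open even when $n=3$, and for $n\geq4$ we do not obtain a K\"ahler current. Tameness is used to discard errors of the form $\e$ times a mixed mass. In Theorem \ref{main} the dimension is used in Proposition \ref{start} and in Lemma \ref{mass}. The latter relies on the fact that divisors are surfaces, which always have pluriclosed metrics.
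\end{remark}

Let us describe the proof of Theorem \ref{main}. Mixed masses such as $\int(\omega+\ddc u)^2\wedge\omega$ can be unbounded, but they grow only polynomially with $\sup|u|$. So one wants to regularize $u$ at a controlled scale. The regularization of Kiselman and Demailly \cite{Kis78, Dem92} loses an amount of positivity proportional to the curvature of $TX$, which is too much. We show that $TX$ has a singular metric which is positive modulo a multiple of $\alpha$, and we regularize this metric repeatedly along its own balls. The process is a contraction. It yields a regularization which loses only $\e\omega$, at a cost of order $\log(1/\e)+\osc\varphi_\e$ in the size of the potentials, away from a fixed analytic set.

The other tools have known sources. Envelopes were used to bound Morse integrals in \cite{WN19, KT21}, and Proposition \ref{current} extends to the non-K\"ahler case an inequality found in \cite[Proposition 5.3]{LMMQ26}, which rests on \cite[Proposition 2.3]{Tos26}. We also use Berndtsson's theorem on Bergman kernels \cite{Ber06}.

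Section 2 collects the preliminary results. Section 3 contains the proofs of Theorems \ref{volume} and \ref{main}. Three lemmas of Section 2 are proved in the appendix.

\section{Preliminaries}

From now on $\omega$ is a Gauduchon metric, that is, $\ddc\omega^{n-1}=0$ \cite{Gau77}. For a smooth real $(1,1)$-form $\eta$, closed or not, we write $\eta_u=\eta+\ddc u$, and we call $u$ $\eta$-psh if it is quasi-psh and $\eta_u\geq0$. In local statements the constant $-\infty$ counts as psh. Stokes' formula applies to $C^{1,1}$ functions by approximation in $W^{2,p}$.

Let $Y$ be a compact complex manifold of dimension $d$. Let $(\eta)_+^d$ be equal to $\eta^d$ where $\eta>0$ and to $0$ elsewhere, and put
$$I(\eta)=\inf_{\psi\in C^2(Y)}\int_Y(\eta_\psi)_+^d .$$
The infimum is unchanged if $\psi$ is required to be smooth.

\begin{lemma}\label{envelope}
Let $\chi$ be a hermitian metric on $Y$, let $\psi\in C^2(Y)$, and let $u$ be the largest $\chi$-psh function with $u\leq\psi$. Then $u\in C^{1,1}$ and $u\geq\min\psi$. Almost everywhere, $\chi_u^d=0$ on $\{u<\psi\}$ and $\chi_u=\chi_\psi$ on $\{u=\psi\}$. For every smooth $(1,1)$-form $\theta\geq0$,
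\begin{equation}\label{env}
\int_Y\big(\chi_u^d-d\,\chi_u^{d-1}\wedge\theta\big)\leq\int_Y(\chi_\psi-\theta)_+^d .
\end{equation}
\end{lemma}

\begin{proof}
The regularity is the theorem of Chu and Zhou \cite{CZ19}, and the vanishing of $\chi_u^d$ off the contact set is the usual balayage property (see \cite{GL22}). The Hessian of the $C^{1,1}$ function $u-\psi$ vanishes almost everywhere on its zero set.

Where $\chi_u^d=0$, the integrand on the left of (\ref{env}) is nonpositive. At almost every other point $\chi_u=\chi_\psi>0$. If $b_j\geq0$ are the eigenvalues of $\theta$ with respect to $\chi_\psi$, the integrand is $(1-\sum b_j)\chi_\psi^d$. When this is positive, all $b_j<1$ and $1-\sum b_j\leq\prod(1-b_j)$.
\end{proof}

Given a hermitian metric $\chi$ and $0<\kappa<1$, define pointwise
$$F_\kappa(\eta)=\min\Big\{\frac1d\tr_\gamma\eta\ :\ \gamma^d=\chi^d,\quad \kappa\chi\leq\gamma\leq\kappa^{-1}\chi\Big\}.$$
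If $\eta>0$, the arithmetic-geometric mean inequality gives $F_\kappa(\eta)\geq(\eta^d/\chi^d)^{1/d}>0$. The operator $u\mapsto F_\kappa(\eta_u)$ is a concave, uniformly elliptic Bellman operator with smooth coefficients. So the following is standard.

\begin{lemma}\label{bellman}
If $\Gamma$ is a smooth function on $Y\times\mathbb R$ with $\partial_s\Gamma(y,s)\geq\kappa$, then the equation $F_\kappa(\eta_u)=\Gamma(y,u)$ has a solution $u\in C^2(Y)$.
\end{lemma}

Indeed, large negative and positive constants are sub- and supersolutions. Perron's method gives a continuous viscosity solution \cite{CIL92}, and it is of class $C^2$ by the Krylov--Safonov and Evans--Krylov--Caffarelli theorems \cite[Chapters 4, 6, 8]{CC95}.

\begin{proposition}\label{current}
Assume $I(\eta)>0$. Let $\chi\geq\eta$ be a hermitian metric and let $L>0$. Then there is an $\eta$-psh function $u\leq0$ with
$$(\eta_u)_{ac}^d\geq e^{dLu}\chi^d,\qquad \int_Ye^{dLu}\chi^d\geq I(\eta).$$
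In particular $\vol(\{\eta\})\geq I(\eta)$ when $\eta$ is closed.
\end{proposition}

\begin{proof}
Solve $F_\kappa(\eta+\ddc u_\kappa)=e^{Lu_\kappa}+\kappa u_\kappa$. At a maximum of $u_\kappa$ the left side is at most $F_\kappa(\eta)\leq1$, so $u_\kappa\leq0$. Hence $(\eta+\ddc u_\kappa)_+^d\leq e^{dLu_\kappa}\chi^d$, and
$$\int_Ye^{dLu_\kappa}\chi^d\geq I(\eta).$$
Thus $\max u_\kappa$ is bounded below. Taking $\gamma=\chi$ gives $\tr_\chi\ddc u_\kappa\geq-C+d\,u_\kappa$. By the weak Harnack inequality \cite[Theorem 8.18]{GT01}, the $u_\kappa$ are bounded in $L^1$. Their Laplacians are then bounded as measures, so along a sequence $\kappa\to0$ they converge in $L^1$ and almost everywhere to some $u\leq0$.

Every smooth metric $\gamma$ with $\gamma^d=\chi^d$ competes in $F_\kappa$ for small $\kappa$. Therefore $\tr_\gamma\eta_u\geq d\,e^{Lu}$ as distributions, for all such $\gamma$. It follows that $\eta_u\geq0$. Minimizing over a countable dense family of $\gamma$ gives the bound on the absolutely continuous part. The integral bound passes to the limit by dominated convergence.
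\end{proof}

The next lemma is a known property of analytic multifunctions with convex values.

\begin{lemma}\label{balls}
Let $G_y$ be semipositive hermitian forms on $\mathbb C^l$, indexed by $y$ in an open subset of $\mathbb C^k$, such that $\log G_y(\zeta)$ is psh in $(y,\zeta)$. Put
$$B_y=\{\xi\in\mathbb C^l:\ |\xi\cdot\zeta|^2\leq G_y(\zeta)\text{ for all }\zeta\}.$$
Then $\log\det G_y$ is psh. If $w$ is psh near $\{(y,\xi):\xi\in B_y\}$, then $y\mapsto\sup_{\xi\in B_y}w(y,\xi)$ is psh.
\end{lemma}

Let $V\to X$ be a holomorphic vector bundle of rank $r$ with trivial determinant. Fix a smooth hermitian metric $g$ on $V$ for which the trivializing section of $\det V$ has norm one. We view hermitian forms as functions on the total space of $V$, and we do not write pullbacks from $X$.

By a \emph{$\gamma$-psh metric} on $V$ we mean a family $H$ of semipositive hermitian forms on the fibres such that $H\leq g$ and $\log H$ is $\gamma$-psh on $V$. We put $\delta_H=\log\det_gH\leq0$. Then $\delta_H$ is $r\gamma$-psh on $X$ by Lemma \ref{balls}, and
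\begin{equation}\label{pinch}
e^{\delta_H}g\leq H\leq g.
\end{equation}

\begin{lemma}\label{convexify}
Let $\Phi\leq\log g$ be a $\gamma$-psh function on $V$ with $\Phi(t\zeta)=\Phi(\zeta)+\log|t|^2$. Assume that $e^{-(r+1)\Phi}$ is integrable on the unit sphere of some fibre. Then there is an $(r+1)\gamma$-psh metric $H$ on $V$ with $\delta_H\not\equiv-\infty$ and
$$\delta_H(x)\geq r(r+1)\inf_{V_x\setminus0}(\Phi-\log g)\qquad\text{for all }x\in X.$$
\end{lemma}

Finally we need a bound on mixed masses, valid on the set where a potential is at most logarithmically singular along a given analytic set.

\begin{lemma}\label{mass}
Let $\dim X=3$, and let $\mathcal J\neq0$ be a coherent ideal sheaf. Let $\rho\leq-1$ be a function which differs locally by a bounded term from $\log\sum|f_k|^2$, where the $f_k$ generate $\mathcal J$. For every $A\geq1$ there is a constant $C$ such that
$$\int_{\{u\geq A(\rho-M)\}}(A\omega+\ddc u)^2\wedge\omega\leq CM^2$$
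for all $M\geq1$ and all $A\omega$-psh functions $u\leq0$ of class $C^{1,1}$.
\end{lemma}

\section{The main result}

\subsection{The volume bound}

\begin{proof}(of Theorem \ref{volume})
By Proposition \ref{current} it is enough to show that $I(\alpha-\beta)$ is at least the right side of (\ref{morse}). Let $\alpha_\e$ and $\beta_\e=\beta+\e\omega+\ddc\psi_\e$ be as in (\ref{nef}), and fix a smooth function $f$. Apply Lemma \ref{envelope} with $\chi=\alpha_\e$, $\theta=\beta_\e$ and $\psi=f-\varphi_\e+\psi_\e$. The forms $\tilde\alpha=\alpha+\ddc(\varphi_\e+u)$ and $\tilde\beta=\beta+\ddc\psi_\e$ are closed, and
\begin{align*}
\int_X(\alpha-\beta+\ddc f)_+^n&\geq\int_X(\tilde\alpha+\e\omega)^n-n(\tilde\alpha+\e\omega)^{n-1}\wedge(\tilde\beta+\e\omega)\\
&=\{\alpha\}^n-n\{\alpha\}^{n-1}\cdot\{\beta\}+R_\e .
\end{align*}
Here $R_\e$ is a fixed linear combination of the terms $\e^k\int_X\tilde\alpha^p\wedge\tilde\beta^q\wedge\omega^k$ with $k\geq1$ and $p+q=n-k$. We check that $R_\e\to0$.

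In case $(c)$ these integrals do not depend on the potentials.

In case $(a)$ the oscillations of $\varphi_\e+u$ and $\psi_\e$ are bounded by some $D_\e\geq1$ with $\e D_\e^{n-1}\to0$, because $\min\psi\leq u\leq\psi$. The Chern--Levine--Nirenberg inequality in coordinate balls gives $\int_X\tilde\alpha^p\wedge\tilde\beta^q\wedge\omega^k=O(D_\e^{n-k})$.

In case $(b)$ the two terms containing $\e\,\tilde\alpha^2\wedge\omega$ cancel. Since $\ddc\omega^2=0$,
$$R_\e=-6\e\int_X\tilde\alpha\wedge\tilde\beta\wedge\omega+O(\e^2)
=-6\e\int_X\tilde\alpha\wedge(\beta\wedge\omega+\psi_\e\,\ddc\omega)+O(\e^2).$$
The positive form $\tilde\alpha+\e\omega$ has bounded mass, so $R_\e=O(\e(1+\osc\psi_\e))$.
\end{proof}

\subsection{A singular metric}

In the rest of this section $n=3$, the class $\{\alpha\}$ is tame, and $\{\alpha\}^3>0$. We put
\begin{equation}\label{M}
M=M_\e=1+\osc\varphi_\e+\log(1/\e),\qquad\text{so that}\qquad \e M_\e^2\to0.
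\end{equation}
Let $V=T^*X\oplus\Lambda^3TX$, with the metric $g$ induced by $\omega$. It has rank $4$ and trivial determinant.

\begin{proposition}\label{start}
For some $a_0>0$ there is an $a_0\alpha$-psh metric $h$ on $V$ with $\delta_h\not\equiv-\infty$.
\end{proposition}

\begin{proof}
Let $Y$ be the bundle of lines in $V$. It has dimension $6$. The form $\vartheta=\ddc\log g$ descends to a closed form on $Y$ which is the Fubini--Study form on each fibre. Fix $C_1>0$ with $\omega_Y=\vartheta+C_1\omega>0$. For small $t>0$ put
$$\eta=\alpha+\ddc\varphi_t+t\vartheta,\qquad\theta=(C_1+1)t\omega,\qquad\chi=\eta+\theta=\alpha_t+t\omega_Y>0.$$
As $\theta^4=0$, we have for every $u\in C^{1,1}(Y)$
$$\chi_u^6-6\chi_u^5\wedge\theta=\eta_u^6-15\,\eta_u^4\wedge\theta^2-40\,\eta_u^3\wedge\theta^3.$$
The form $\eta$ is closed and $\ddc\theta^2=\ddc\theta^3=0$, so the integral of this expression does not depend on $u$. Lemma \ref{envelope} gives
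$$I(\eta)\geq\int_Y(\chi^6-6\chi^5\wedge\theta).$$

Let $\mu_t=20\,t^3\alpha_t^3\wedge\vartheta^3\leq\chi^6$. By the Chern--Levine--Nirenberg inequality, $\int_X\alpha_t^p\wedge\omega^{3-p}=O(M_t^p)$ for $p\leq2$. With (\ref{M}) this shows that $\int_X\alpha_t^3\to\{\alpha\}^3>0$, and that $\int_Y(\chi^6-\mu_t)$ and $\int_Y\chi^5\wedge\theta$ are $O(t^4M_t^2)=o(t^3)$. Hence $I(\eta)\geq(1-o(1))\int_Y\chi^6$.

Proposition \ref{current} with $L=1/(6t)$ now gives an $\eta$-psh function $u_t\leq0$ with
$$\int_Y(1-e^{u_t/t})\,\mu_t=o(1)\int_Y\mu_t .$$
By Fubini's theorem there are points $x_t\in X$ with $\int_{Y_{x_t}}(1-e^{u_t/t})\vartheta^3\to0$. Identify these fibres with $\mathbb P^3$ by unitary frames. The restrictions of $u_t/t$ are then nonpositive $\vartheta$-psh functions on $\mathbb P^3$ which tend to $0$ in measure, hence in $L^1$. By upper semicontinuity, their Lelong numbers tend to $0$ uniformly. By Skoda's theorem, $e^{-5u_t/t}$ is integrable on $Y_{x_t}$ for $t$ small.

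Fix such a $t$. The function $\Phi=\log g+(u_t+\varphi_t)/t\leq\log g$ is $t^{-1}\alpha$-psh on $V$. Lemma \ref{convexify} gives $h$, with $a_0=5/t$.
\end{proof}

\subsection{Regularizing the metric along its own balls}

Fix finitely many coordinate balls $U_i''\Subset U_i'\Subset U_i$, each relatively compact in a larger coordinate ball, such that the $U_i''$ cover $X$. Scale the coordinates $z=z^i$ so that $c_0\,\ddc|z|^2\leq\omega\leq\ddc|z|^2$ for some $c_0>0$. On the larger balls fix holomorphic frames of $V$ of determinant one, and smooth functions $p_i$ with $\ddc p_i=\alpha$. Fix also $\nu_i\in C_c^\infty(U_i')$ with $0\leq\nu_i\leq1$ and $\nu_i=1$ on $U_i''$. In what follows $\e$ is small, and all constants are independent of $\e$.

We will glue functions in the usual way.

\medskip
\noindent(G) \emph{Let $w_i$ be $\gamma$-psh functions on $U_i'$, or on $V|_{U_i'}$, with $w_j\leq w_i+C\e$ on all overlaps. Then $\max_i(w_i+2C\e\nu_i)$ is globally defined and $(\gamma+C'\e\omega)$-psh.}
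\medskip

Let $\mathcal H(a,b)$ be the set of $(a\alpha_\e+b\omega)$-psh metrics on $V$. It increases with $a,b\geq0$. Take $H\in\mathcal H(a,b)$ and write $\delta=\delta_H$. On $U_i$ put
$$P_i=p_i+\varphi_\e+\e|z|^2,\qquad q_i=aP_i+b|z|^2.$$
The functions $P_i$, $q_i$, $\log H+q_i$ and $\delta+4q_i$ are psh, and
\begin{equation}\label{q}
\ddc P_i\leq\alpha_\e+C\e\omega,\qquad\ddc q_i\leq a\alpha_\e+C(a\e+b)\omega .
\end{equation}
To $H$ we attach the balls
$$B_x=\{\xi\in T_xX:\ |\langle\xi,\zeta\rangle|^2\leq\e^2e^{2\delta(x)}H_x(\zeta)\text{ for all }\zeta\in T_x^*X\}.$$
By (\ref{pinch}),
\begin{equation}\label{radii}
\{|\xi|\leq\e e^{3\delta(x)/2}\}\subset B_x\subset\{|\xi|\leq\e e^{\delta(x)}\}.
\end{equation}
Write $x+_i\xi$ for the point with coordinates $z^i(x)+dz^i(\xi)$. We need two properties of these balls.

First, they hardly depend on the chart. We have $x+_j\xi=x+_i\xi'$ with $|\xi'-\xi|\leq C|\xi|^2$. If $\xi\in e^\tau B_x$ and $\tau\leq0$, then (\ref{radii}) gives $\xi'-\xi\in C\e e^\tau B_x$. So there is a constant $C_0$, independent of $H$, with
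\begin{equation}\label{charts}
x+_je^{\tau-C_0\e}B_x\subset x+_ie^\tau B_x\qquad(x\in U_i'\cap U_j',\ \tau\leq0).
\end{equation}

Second, they preserve plurisubharmonicity. Call a function $W(x,\zeta,\tau)$ on $U_i'\times\mathbb C^4\times(-\infty,0)$ \emph{admissible} if
$$W\big(x,\zeta,\operatorname{Re}\sigma+\tfrac92q_i(x)\big)\quad\text{is psh on}\quad\{\operatorname{Re}\sigma+\tfrac92q_i(x)<0\}.$$
The function $2\operatorname{Re}\sigma+9q_i+2\delta+\log H$ is psh. So by Lemma \ref{balls}, the function $\sup_{\xi\in e^\tau B_x}w(x+_i\xi,\zeta)$ is admissible whenever $w$ is psh on $U_i\times\mathbb C^4$. The function $2\tau+\delta+\log H$ is admissible too. Admissibility is preserved by adding a psh function of $x$, and by $(W_1,W_2)\mapsto\log(e^{W_1}+e^{W_2})$.

The domain $\{\operatorname{Re}\sigma+\frac92q_i<0\}$ is pseudoconvex, since $q_i$ is psh. Kiselman's minimum principle \cite{Kis78} therefore shows that, for $W$ admissible and $c>0$,
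\begin{equation}\label{kiselman}
\inf_{\tau<0}\,(W-c\tau)+\tfrac{9c}2\,q_i\quad\text{is psh}.
\end{equation}

\begin{proposition}\label{contraction}
There are constants $a,A\geq1$ and a function $\rho$ as in Lemma \ref{mass} with the following property. For every small $\e$ there is $H\in\mathcal H(a,A\e)$ with
$$\delta_H\geq A(\rho-M_\e).$$
\end{proposition}

\begin{proof}
Let $h$ and $a_0\geq1$ be given by Proposition \ref{start}, and put $a=10a_0$. Let $m\geq6$ be an integer, to be fixed below, and put $c=6/m$. Let $\mathcal J\neq0$ be the sheaf of germs $f$ for which $|f|^2e^{-m\delta_h}$ is integrable. It is coherent by Nadel's theorem.

Choose generators $f_{ik}$ of $\mathcal J$ near $\overline{U_i}$, scaled so that $|f_i|^2:=\sum_k|f_{ik}|^2\leq1/4$ on $U_i$. Put $\rho=\log\sum_i\nu_i|f_i|^2-C_m$, with $C_m$ so large that $\rho\leq\log|f_i|^2$ on every $U_i$. The mean value inequality for $|f_i|^2$ gives, for $x\in U_i'$ and small $s>0$,
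\begin{equation}\label{meanvalue}
\sup_{|z-z(x)|\leq s}\delta_h\geq\frac1m\rho(x)+c\log s-C_m.
\end{equation}
Here and below $C_m$ may depend on $m$, while $C$ does not.

Given $H\in\mathcal H(a,b)$, we construct a new metric $H^\sharp$. In the frame over $U_i$ put
$$S_i(x,\zeta,\tau)=e^{-a_0(\varphi_\e+M+p_i)(x)}\sup_{\xi\in e^\tau B_x}\big(e^{a_0p_i}h\big)(x+_i\xi,\zeta)+e^{2\tau+\delta(x)}H_x(\zeta),$$
$$w_i=\inf_{\tau<0}\,(\log S_i-c\tau).$$
Since $\log h+a_0p_i$ is psh, the function $\log S_i+a_0P_i$ is admissible. By (\ref{kiselman}) and (\ref{q}), $w_i$ is psh with respect to
$$\big(a_0+\tfrac92ca\big)\alpha_\e+C(\e+cb)\omega.$$
We have $0\leq\varphi_\e+M\leq M$, so $w_i\leq\log g+C$. In the other direction, use $h\geq e^{\delta_h}g$, the first inclusion in (\ref{radii}), and (\ref{meanvalue}). The terms in $\tau$ cancel, and we get
\begin{equation}\label{lower}
w_i\geq\log g+\frac\rho m+c\Big(\log\e+\frac32\delta\Big)-a_0M-C_m.
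\end{equation}

Next we compare two charts. Let $y=x+_j\xi$ with $\xi\in e^{\tau-C_0\e}B_x$. By (\ref{charts}), $y\in x+_ie^\tau B_x$. The two vectors of $V_y$ obtained by transporting $\zeta\in V_x$ in the frames $i$ and $j$ differ by at most $C|\xi||\zeta|$. By (\ref{radii}) and (\ref{pinch}),
$$|\xi||\zeta|\leq\e\big(e^{2\tau+\delta(x)}H_x(\zeta)\big)^{1/2}\leq\e\,S_i(x,\zeta,\tau)^{1/2}.$$
Now $h_y^{1/2}$ is a seminorm bounded by $g^{1/2}$, and the functions $p_i,p_j$ vary by $O(\e)$ between $x$ and $y$. Hence $S_j(x,\zeta,\tau-C_0\e)\leq e^{C\e}S_i(x,\zeta,\tau)$, and so $w_j\leq w_i+C\e$.

Glue the $w_i$ by (G), and subtract a constant to get a function $\Phi\leq\log g$. Lemma \ref{convexify}, with $r=4$, turns $\Phi$ into a metric $H^\sharp$. By (\ref{lower}), provided $\delta\not\equiv-\infty$,
$$H^\sharp\in\mathcal H\big(5a_0+\tfrac{45}2ca,\ C_2(\e+cb)\big),\qquad\delta_{H^\sharp}\geq30c\,\delta+C_m(\rho-M).$$
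The constant $C_2$ does not depend on $m$, $b$ or $H$. Fix $m$ so large that $30c\leq1/2$ and $C_2c\leq1/2$. Then
$$H^\sharp\in\mathcal H\big(a,\tfrac12b+C_2\e\big),\qquad\delta_{H^\sharp}\geq\tfrac12\delta_H+C_m(\rho-M).$$
Start from $g\in\mathcal H(a,C_1)$, for which $\delta_g=0$, and iterate. All the iterates satisfy $\delta_H\geq2C_m(\rho-M)$, and after finitely many steps they lie in $\mathcal H(a,3C_2\e)$.
\end{proof}

\subsection{The K\"ahler current}

\begin{proposition}\label{big}
The class $\{\alpha\}$ contains a K\"ahler current.
\end{proposition}

\begin{proof}
Keep $a,A,\rho$ and the $f_i$ from Proposition \ref{contraction}. Let $A'\geq1$ be a constant, to be fixed in Step 3. The plan is to find a potential which is strictly positive except where it lies below the barrier $A'(\rho-M)$, and then to remove this exceptional set by regularization.

\medskip
\noindent\emph{Step 1. There is $c_1\in(0,1)$, depending on $A'$ but not on $\e$, with the following property. Put $\lambda=c_1/M^2$. If $\psi\in C^2(X)$ and $A'(\rho-M)-1\leq\psi\leq0$, then $\alpha_\psi-\lambda\omega$ is positive definite at some point.}

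Suppose that it is nowhere positive definite. For small $t>0$ let $u$ be the largest $(\alpha+t\omega)$-psh function below $\psi$, and put $T=\alpha_u+t\omega$. Lemma \ref{envelope} applies, with $\chi=\alpha_t$ and the obstacle $\psi-\varphi_t$. Since $\ddc\omega^2=0$,
$$\int_XT^3\geq\int_X(T^3-3t\,T^2\wedge\omega)=\int_X(\alpha_u^3-3t^2\alpha_u\wedge\omega^2-2t^3\omega^3)=\{\alpha\}^3-O(t^2).$$
The measure $T^3$ is carried by $\{u=\psi\}$. Almost everywhere on this set the smallest eigenvalue of $T$ is at most $\lambda+t$, so $T^3\leq3(\lambda+t)T^2\wedge\omega$. On the same set $u\geq(A'+1)(\rho-M)$. Lemma \ref{mass} gives $\int_XT^3\leq C(\lambda+t)M^2$. Letting $t\to0$ we find $\{\alpha\}^3\leq Cc_1$, which is false for $c_1$ small.

\medskip
\noindent\emph{Step 2. Local psh functions.}
For small $\kappa>0$ consider the smooth negative function $\ell_\kappa=A'(\log(e^\rho+\kappa)-M)$. Let $k$ be a smooth nondecreasing function on $\mathbb R$ with $k=0$ on $(-\infty,0]$ and $k(1)=1$. By Lemma \ref{bellman}, with $\chi=\omega$, we can solve
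$$F_\kappa(\alpha-\lambda\omega+\ddc u_\kappa)=\kappa u_\kappa+\Lambda\big(k(u_\kappa)-k(\ell_\kappa-u_\kappa)\big).$$
Choose $\Lambda=\Lambda_\kappa$ large. Looking at a maximum of $u_\kappa$ and at a minimum of $u_\kappa-\ell_\kappa$, we get $\ell_\kappa-1\leq u_\kappa\leq1$. If $u_\kappa\leq0$ everywhere, then the right side is nonpositive, which contradicts Step 1. So
\begin{equation}\label{sup}
0<\max u_\kappa\leq1.
\end{equation}
On the set $\{u_\kappa\geq\ell_\kappa\}$ the right side is at least $\kappa\min\ell_\kappa$, which tends to $0$ with $\kappa$.

On $U_i$ put $r_i=p_i-c_0\lambda|z|^2$, and fix a constant $C_3\geq1+\sup|r_i|$ valid for all $i$ and all $\lambda\leq1$. Define
$$v_{i,\kappa}=\max\big\{u_\kappa+r_i,\ A'(\log(|f_i|^2+\kappa)-M)+C_3\big\}.$$
The second entry is psh. Where the first entry is the larger one, $u_\kappa>\ell_\kappa$. Moreover $\ddc(u_\kappa+r_i)\geq\alpha-\lambda\omega+\ddc u_\kappa$. Hence, for each smooth metric $\gamma$ with $\gamma^3=\omega^3$, we have $\tr_\gamma\ddc v_{i,\kappa}\geq-o(1)$ as $\kappa\to0$.

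Along a sequence $\kappa\to0$, the $v_{i,\kappa}$ therefore converge in $L^1_{loc}$ to psh functions $v_i\leq2C_3$ on $U_i$. Put $\ell_i=A'(\log|f_i|^2-M)+C_3$. On $U_i\cap U_j$ we have
\begin{equation}\label{compare}
v_j-r_j\leq\max\{v_i-r_i,\ \ell_j-r_j\}.
\end{equation}
This holds almost everywhere by passing to the limit, and then everywhere because both sides are quasi-psh.

We claim that the $v_i$ are bounded in $L^1_{loc}(U_i)$, independently of $A'$ and of the small number $\e$. We may assume that the maxima of the $u_\kappa$ are all attained in the same $U_j''$. For this index the claim follows from (\ref{sup}) and the weak Harnack inequality. Suppose the claim holds for some $j$, and let $U_i''$ meet $U_j''$. Then $v_j\geq-C$ at some point of the intersection. Since $\ell_j\leq C_3-M$ and $M$ is large, (\ref{compare}) gives $v_i\geq-C'$ at that point. This proves the claim for $i$, and by connectedness for all indices.

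The supremum of a psh function on a ball of radius $s$ is convex in $\log s$. So there are constants $C_4\geq1$ and $s_0>0$, independent of $A'$ and $\e$, with
\begin{equation}\label{doubling}
\sup_{|z-z(x)|\leq s}v_i\geq C_4\log s\qquad(x\in U_i',\ 0<s\leq s_0).
\end{equation}

\medskip
\noindent\emph{Step 3. Regularization.}
Now fix $A'=8C_4(A+1)$. Take $H$ from Proposition \ref{contraction}, with its balls $B_x$, and put
$$W_i(x,\tau)=\sup_{\xi\in e^\tau B_x}v_i(x+_i\xi).$$
Let $x\in U_i'$ with $\rho(x)>-\infty$, and put $R=\log(1/\e)-\delta_H(x)$. Then
\begin{equation}\label{R}
\log(1/\e)\leq R\leq(A+1)(M-\rho(x)).
\end{equation}
By (\ref{radii}), $B_x$ contains the ball of radius $e^{-3R/2}$ and lies in the ball of radius $e^{-R}$. For small $\e$, (\ref{doubling}) gives
$$W_i(x,\tau)\geq C_4(\tau-2R)\quad(\tau\leq0),\qquad W_i(x,R/2)\leq2C_3\leq C_4R/2.$$
The function $W_i(x,\cdot)$ is convex, so its slope on $\tau\leq0$ is at most $c:=5C_4$. Therefore
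$$w_i(x):=\inf_{\tau<0}\,(W_i(x,\tau)-c\tau)=W_i(x,0).$$
By (\ref{kiselman}), the function $w_i+\frac{9c}2q_i$ is psh on $U_i'$. By (\ref{q}), with $b=A\e$, and with $a'=9ca/2$,
\begin{equation}\label{gain}
\ddc(w_i-r_i)\geq-\alpha-a'(\alpha+\ddc\varphi_\e)+(c_0\lambda-C\e)\omega .
\end{equation}

It remains to glue. Let $x\in U_i'\cap U_j'$ with $\rho(x)>-\infty$. Let $y$ be a point where $v_j$ attains its maximum on $x+_je^{-C_0\e}B_x$. Then $v_j(y)\geq-3C_4R$. On the other hand $|f_j(y)|^2\leq C(e^{\rho(x)}+e^{-2R})$. By (\ref{R}), for small $\e$,
$$\log|f_j(y)|^2-M\leq-\frac R{2(A+1)},\qquad\text{so}\qquad\ell_j(y)\leq-4C_4R+C_3<v_j(y).$$
Thus the barrier plays no role at $y$, and (\ref{compare}) gives $v_j(y)-r_j(y)\leq v_i(y)-r_i(y)$. By (\ref{charts}), $y\in x+_iB_x$. The functions $r_i,r_j$ vary by $O(\e)$ between $x$ and $y$, and $W_j(x,0)\leq W_j(x,-C_0\e)+cC_0\e$. Hence
$$w_j-r_j\leq w_i-r_i+C\e .$$
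This holds outside an analytic set, hence everywhere on the overlap.

By (G) and (\ref{gain}) there is a quasi-psh function $w$ on $X$ with
$$(1+a')\alpha+\ddc(w+a'\varphi_\e)\geq\Big(\frac{c_0c_1}{M_\e^2}-C\e\Big)\omega.$$
By (\ref{M}), the right side is positive for $\e$ small.
\end{proof}

\begin{proof}(of Theorem \ref{main})
We first check that $\{\alpha\}^2\cdot\{\beta\}\geq0$. The nef class $\{\beta\}$ contains a positive current $T$, and
$$0\leq\int_X\alpha_\e^2\wedge T=\{\alpha\}^2\cdot\{\beta\}+2\e\int_X(\alpha\wedge\omega+\varphi_\e\,\ddc\omega)\wedge T+\e^2\int_X\omega^2\wedge T.$$
The last two terms tend to $0$ by tameness. The hypothesis thus forces $\{\alpha\}^3>0$, and Proposition \ref{big} gives a K\"ahler current on $X$.

By \cite{DP04} there is a modification $\mu:\widetilde X\to X$ with $\widetilde X$ K\"ahler. The pullbacks of $\{\alpha\}$ and $\{\beta\}$ are nef and have the same intersection numbers. By Theorem \ref{volume}$(c)$, the class $\mu^*\{\alpha-\beta\}$ satisfies (\ref{morse}). On a K\"ahler manifold, a class of positive volume contains a K\"ahler current \cite{Bou02}. Finally, $\mu_*$ sends K\"ahler currents to K\"ahler currents and preserves $\int T_{ac}^3$.
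\end{proof}

\section{Appendix}

\subsection{Proof of Lemma \ref{balls}}
\begin{proof}
The statement is local. Convolve $G$ in $y$ with a radial kernel of radius $1/j$, add $|\zeta|^2/j$, and multiply by $e^{|y|^2/j}$. This gives smooth metrics $G^j$ of strictly negative Griffiths curvature which decrease to $G$. Their determinants are log-psh, hence so is $\det G$.

The corresponding compact balls $B_y^j$ decrease to $B_y$. Since $w$ is upper semicontinuous, the suprema of $w$ over them decrease to the supremum over $B_y$. So we may assume that $G$ is smooth and strictly negatively curved. Then $B_y$ is the unit ball of the dual metric $G^*$, which is strictly positively curved.

The supremum is upper semicontinuous in $y$. Suppose that at $y_0$ it is attained at $\xi_0$. Let $\xi(y)$ be the section through $\xi_0$ with constant coefficients in a holomorphic frame which is normal for $G^*$ at $y_0$. If $\xi_0\neq0$, then
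$$G_y^*(\xi(y))\leq G^*_{y_0}(\xi_0)-c|y-y_0|^2+O(|y-y_0|^3)$$
with $c>0$. So in all cases $\xi(y)\in B_y$ near $y_0$. The supremum dominates the psh function $w(y,\xi(y))$, with equality at $y_0$. It therefore satisfies the submean inequality on small circles centred at $y_0$.
\end{proof}

\subsection{Proof of Lemma \ref{convexify}}
\begin{proof}
For $f\in V_x^*$ put
$$Q_x(f)=\int_{\{g(\zeta)=1\}}|f(\zeta)|^2e^{-(r+1)\Phi(\zeta)}\,d\sigma(\zeta),\qquad H_x(\zeta)=\sup_{f\neq0}\frac{|f(\zeta)|^2}{Q_x(f)}.$$
The invariant measure $d\sigma$ is normalized so that $H=g$ when $\Phi=\log g$. Then $H_x$ is a semipositive hermitian form, and $H\leq g$. It is definite wherever $e^{-(r+1)\Phi}$ is integrable on the sphere. The lower bound on $\delta_H$ is immediate. It remains to prove that $\log H$ is $(r+1)\gamma$-psh.

Work over a small ball, in a frame of determinant one, and let $q$ be smooth with $\ddc q\geq\gamma$. Put $\widetilde\Phi=\Phi+q$. The domain $\Omega=\{\widetilde\Phi<0\}$ is pseudoconvex. Let $K_x(\zeta)$ be the Bergman kernel of the fibre $\Omega_x$, on the diagonal, for the weight $e^{-r\widetilde\Phi}$. Berndtsson's theorem \cite[Theorem 1.1]{Ber06} states that, for a psh weight on a pseudoconvex domain, $\log K_x(\zeta)$ is psh in $(x,\zeta)$.

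By circular symmetry $K_x=\sum_kK_x^{(k)}$, where $K_x^{(k)}$ is the kernel of the homogeneous polynomials of degree $k$. Nonzero constants are not square integrable, so $K^{(0)}_x=0$. Polar coordinates give, for $f$ linear,
$$\int_{\Omega_x}|f|^2e^{-r\widetilde\Phi}=c_r\,e^{-(r+1)q(x)}Q_x(f).$$
Hence $K^{(1)}=c_r^{-1}e^{(r+1)q}H$. This is the decreasing limit of $t^{-2}K_x(t\zeta)$ as $t\searrow0$, so $\log H+(r+1)q$ is psh. Near any given point we can take $\ddc q$ arbitrarily close to $\gamma$, and the lemma follows.
\end{proof}

\subsection{Proof of Lemma \ref{mass}}
\begin{proof}
Pull back by a log resolution of $\mathcal J$, and increase $A$. We may then assume that $\rho=\sum_{i=1}^p\log|s_i|^2$, where $p\geq1$, $|s_i|<1$, and the $s_i$ define smooth surfaces $E_i$ with normal crossings. (If $\mathcal J$ is trivial, first blow up a point.) It suffices to bound the integral over each of the sets $R_i=\{|s_i|=\min_j|s_j|\}$. Fix $i$ and put
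$$\ell=\log\frac{|s_i|^{4p}}{|s_i|^{4p}+\prod_{j\neq i}|s_j|^2}\leq0 .$$
On $R_i$ we have $\ell\leq\log|s_i|^{2p}\leq\rho$.

Let $\mu:X'\to X$ be a log resolution of the ideal $(s_i^{2p},\prod_{j\neq i}s_j)$, and let $\omega'$ be a hermitian metric on $X'$. Then $\mu^*\ell=\log|s_D|^2$ up to a smooth function, for an effective divisor $D$ with normal crossing support. The components of $D$ are the strict transform of $E_i$ and some divisors whose images have dimension at most one.

By Gauduchon's theorem on the surface $E_i$, there is a hermitian metric $\omega_i$ on $X$ whose restriction to $E_i$ is $\ddc$-closed. Put $\Omega=\mu^*\omega_i\geq0$. Then the restriction of the $(2,2)$-form $\ddc\Omega$ to each component of $D$ is zero.

Let $v$ be a regularized maximum of $\mu^*u$ and $A(\mu^*\ell-M)-3$, equal to the larger entry where the two differ by at least $1$. Then $v\in C^{1,1}(X')$, $v$ is $C\omega'$-psh, and
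$$|v|\leq C\big(M+\big|\log|s_D|\big|\big).$$
Moreover $v=\mu^*u$ near the preimage of $R_i\cap\{u\geq A(\rho-M)\}$. So it is enough to bound $\int_{X'}(C\omega'+\ddc v)^2\wedge\Omega$. By Stokes' formula this integral equals
$$O(M)-\int_{X'}i\partial v\wedge\bar\partial v\wedge\ddc\Omega .$$

Take a coordinate polydisc in which $D$ is supported on $\bigcup_{j\in J}\{z_j=0\}$. Put $t_j=|z_j|$ for $j\in J$, and $t_j=1$ otherwise. The last integrand has density $\sum b_{jk}\,\partial_jv\,\overline{\partial_kv}$ with $b_{jk}$ smooth. For $j\in J$, the coefficient $b_{jj}$ vanishes on $\{z_j=0\}$, because the restriction of $\ddc\Omega$ does. So $|b_{jj}|\leq Ct_j$. For the other terms use
$$2|\partial_jv||\partial_kv|\leq\frac{t_j}{t_k}|\partial_jv|^2+\frac{t_k}{t_j}|\partial_kv|^2 .$$
The density is thus at most
\begin{equation}\label{density}
C\sum_jt_j\,|\partial_jv|^2\prod_{k\neq j}t_k^{-1}.
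\end{equation}

Fix $j$ and freeze the other variables. The function $\tilde v=v+C|z_j|^2$ is subharmonic in $z_j$, and
$$|\tilde v|\leq\Lambda+C\log(1/t_j),\qquad\text{where}\qquad\Lambda=C\Big(M+\sum_{k\neq j}\log(1/t_k)\Big).$$
Let $w$ be $t_j$ times a cutoff function of $z_j$. Then $|\Delta w|\leq C/t_j$ and $|w\tilde v|\leq C\Lambda$. The mass of $\Delta\tilde v$ on the support of $w$ is at most $C\|\tilde v\|_{L^1}\leq C\Lambda$. Therefore
$$\int w|\nabla\tilde v|^2=\frac12\int\tilde v^2\Delta w-\int w\,\tilde v\,\Delta\tilde v\leq C\Lambda^2 .$$
The integral of $\Lambda^2\prod_{k\neq j}t_k^{-1}$ in the remaining variables is at most $CM^2$. Hence (\ref{density}) has integral at most $CM^2$ on a smaller polydisc, and finitely many such polydiscs cover $X'$.
\end{proof}

\begin{thebibliography}{LMMQ26}

\bibitem[Ber06]{Ber06} B. Berndtsson, \emph{Subharmonicity properties of the Bergman kernel and some other functions associated to pseudoconvex domains}, Ann. Inst. Fourier 56 (2006).

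\bibitem[Bou02]{Bou02} S. Boucksom, \emph{On the volume of a line bundle}, Internat. J. Math. 13 (2002).

\bibitem[BDPP13]{BDPP13} S. Boucksom, J.-P. Demailly, M. P\u{a}un, T. Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. 22 (2013).

\bibitem[CC95]{CC95} L. Caffarelli, X. Cabr\'e, \emph{Fully nonlinear elliptic equations}, Amer. Math. Soc., 1995.

\bibitem[Chi16]{Chi16} I. Chiose, \emph{The K\"ahler rank of compact complex manifolds}, J. Geom. Anal. 26 (2016).

\bibitem[CZ19]{CZ19} J. Chu, B. Zhou, \emph{Optimal regularity of plurisubharmonic envelopes on compact Hermitian manifolds}, Sci. China Math. 62 (2019).

\bibitem[CIL92]{CIL92} M. Crandall, H. Ishii, P.-L. Lions, \emph{User's guide to viscosity solutions of second order partial differential equations}, Bull. Amer. Math. Soc. 27 (1992).

\bibitem[Dem85]{Dem85} J.-P. Demailly, \emph{Champs magn\'etiques et in\'egalit\'es de Morse pour la $d''$-cohomologie}, Ann. Inst. Fourier 35 (1985).

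\bibitem[Dem92]{Dem92} J.-P. Demailly, \emph{Regularization of closed positive currents and intersection theory}, J. Algebraic Geom. 1 (1992).

\bibitem[DP04]{DP04} J.-P. Demailly, M. P\u{a}un, \emph{Numerical characterization of the K\"ahler cone of a compact K\"ahler manifold}, Ann. of Math. 159 (2004).

\bibitem[Gau77]{Gau77} P. Gauduchon, \emph{Le th\'eor\`eme de l'excentricit\'e nulle}, C. R. Acad. Sci. Paris 285 (1977).

\bibitem[GT01]{GT01} D. Gilbarg, N. Trudinger, \emph{Elliptic partial differential equations of second order}, Springer, 2001.

\bibitem[GL22]{GL22} V. Guedj, C. H. Lu, \emph{Quasi-plurisubharmonic envelopes 2: Bounds on Monge--Amp\`ere volumes}, Algebr. Geom. 9 (2022).

\bibitem[Kis78]{Kis78} C. O. Kiselman, \emph{The partial Legendre transformation for plurisubharmonic functions}, Invent. Math. 49 (1978).

\bibitem[KT21]{KT21} S. Ko{\l}odziej, V. Tosatti, \emph{Morse-type integrals on non-K\"ahler manifolds}, Pure Appl. Math. Q. 17 (2021).

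\bibitem[LWZ24]{LWZ24} Y. Li, Z. Wang, X. Zhou, \emph{Degenerate complex Monge--Amp\`ere type equations on compact Hermitian manifolds and applications}, Trans. Amer. Math. Soc. 377 (2024).

\bibitem[LMMQ26]{LMMQ26} B. Liu, X. Ma, G. Marinescu, X. Qin, \emph{Strong transcendental holomorphic Morse inequality on compact K\"ahler manifolds}, arXiv:2612.11167.

\bibitem[Ngu16]{Ngu16} N. C. Nguyen, \emph{The complex Monge--Amp\`ere type equation on compact Hermitian manifolds and applications}, Adv. Math. 286 (2016).

\bibitem[Pop16]{Pop16} D. Popovici, \emph{Sufficient bigness criterion for differences of two nef classes}, Math. Ann. 364 (2016).

\bibitem[Siu84]{Siu84} Y.-T. Siu, \emph{A vanishing theorem for semipositive line bundles over non-K\"ahler manifolds}, J. Differential Geom. 19 (1984).

\bibitem[Tos26]{Tos26} V. Tosatti, \emph{Transcendental Morse inequality on K\"ahler manifolds}, arXiv:2608.30153.

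\bibitem[WN19]{WN19} D. Witt Nystr\"om, \emph{Duality between the pseudoeffective and the movable cone on a projective manifold}, with an appendix by S. Boucksom, J. Amer. Math. Soc. 32 (2019).

\bibitem[XZ26]{XZ26} M. Xia, K. Zhang, \emph{A counterexample to the bounded mass property}, arXiv:2608.21053.

\bibitem[Xia15]{Xia15} J. Xiao, \emph{Weak transcendental holomorphic Morse inequalities on compact K\"ahler manifolds}, Ann. Inst. Fourier 65 (2015), arXiv:1308.2878.

\end{thebibliography}

\end{document}
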